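\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{quest*}{Question}
\newtheorem*{fact*}{Fact}
\newtheorem*{crit*}{Bowditch's criterion}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CG}{\mathcal G}
\newcommand{\GPL}{\mathcal G_{\mathrm{PL}}}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CB}{\mathcal B}
\newcommand{\CL}{\mathcal L}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}

\begin{document}

\title[Klein bottle bundles with no flat connection]{A Milnor--Wood inequality\\ for the Klein bottle}
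\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Euler number of a flat Klein bottle bundle over a closed oriented surface of genus $g\ge1$ is at most a universal constant times $2g-2$. The holonomy may consist of arbitrary homeomorphisms. As a consequence, over every closed oriented hyperbolic surface there are smooth bundles with closed surface fiber which admit no flat connection, even topologically and even after passing to a finite cover of the base. The proof constructs a rotation number for homeomorphisms of the open M\"obius band.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g$ and let $F$ be a manifold. An $F$--bundle over $\Sigma$ is \emph{topologically flat} if it is isomorphic to
\[(\widetilde\Sigma\times F)/\pi_1(\Sigma)\to\Sigma\]
for some action of $\pi_1(\Sigma)$ on $F$ by homeomorphisms. A smooth bundle with closed fiber and a flat connection has this form, with an action by diffeomorphisms. Milnor \cite{Milnor} and Wood \cite{Wood} showed that an oriented circle bundle over a surface of genus $g\ge1$ is flat exactly when its Euler number $e$ satisfies $\abs e\le 2g-2$.

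Much less is known when the fiber is a surface. Bestvina--Church--Souto \cite{BCS} used Milnor's inequality to rule out flat connections which keep a given section parallel, or which are invariant under a given finite group. They asked whether some bundle over a surface, with closed surface fiber, has no flat connection at all; see also \cite{KM,MT}. There are elementary examples with torus fiber when the base is a sphere or a torus, since the holonomy then preserves a measure \cite{HT}. Over a hyperbolic base we know of no example in the literature, for any closed surface as fiber.

One would like to obtain an example from a Milnor--Wood inequality for the full homeomorphism group of the fiber. So far the results in this direction have been negative. The inequality fails for the plane by Calegari \cite{Calegari}, for the torus by Mann--Rosendal \cite{MR}, and for Seifert fibered $3$--manifolds by Mann \cite{Mann}. In this paper we show that it holds for the Klein bottle $K$.

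The circle acts effectively on $K$ by isometries of a flat metric. Let $E_e\to\Sigma$ be the smooth $K$--bundle associated to the principal circle bundle with Euler number $e$.

\begin{thm}\label{main}
There is a constant $C$ such that the following holds for every closed oriented surface $\Sigma$ of genus $g\ge1$. If $E_e\to\Sigma$ is topologically flat, then
\[\abs e\le C\,(2g-2).\]
Conversely, if $\abs e\le 2g-2$ then $E_e$ admits a flat connection, with real-analytic holonomy.
\end{thm}

Both sides of the inequality are multiplied by the degree when we pass to a finite cover of $\Sigma$. Hence we obtain:

\begin{thm}\label{nonflat}
Over every closed oriented surface of genus $g\ge2$ there are infinitely many smooth bundles with fiber the Klein bottle which admit no flat connection. They are not topologically flat, and neither is their pullback to any finite cover of the base.
\end{thm}

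This answers the question of \cite{BCS} affirmatively if non-orientable fibers are allowed. We stress that the fibers considered in \cite{BCS} are orientable of genus at least $2$, and that we do not settle the question for those.

The inequality comes from a theorem about the open M\"obius band. Write it as $M=\R^2/\langle\tau\rangle$, where $\tau(x,y)=(x+1,-y)$, and let $\CG$ be the group of all homeomorphisms of $\R^2$ which commute with $\tau$. No condition is imposed at infinity. By a \emph{core} we mean a one-sided polygonal simple closed curve $\delta\subset M$. Its preimage $\tilde\delta\subset\R^2$ is a line on which $\tau$ acts as a translation.

\begin{thm}\label{rot}
There is a homogeneous quasimorphism $\rot\colon\CG\to\R$ with $\rot(\tau)=1$. If $f\in\CG$ is piecewise linear and preserves the preimage of a core, then $\rot(f)$ is the Poincar\'e translation number of $f$ on that line.
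\end{thm}

In particular, the real Euler classes of the discrete groups $\Homeo_0(M)$ and $\Homeo_0(K)$ are bounded.

Here is the idea of the proof. Any two cores intersect. If they intersect exactly once, then the common point tells us, up to bounded error, how to match positions along their two preimages. We regard this as a connection on the graph $\CX$ whose vertices are the cores and whose edges join cores meeting once. The main step is to show that closed paths of a given length in $\CX$ have uniformly bounded holonomy. This is not a formal matter, because the group has infinitely many orbits of such paths. We show that a very complicated closed path can be simplified by applying a homeomorphism to some of its vertices, and that one-sidedness prevents this from changing the holonomy. We also show that $\CX$ is Gromov hyperbolic. Together these facts let us compare positions along any two cores, with uniformly bounded error around all triangles.

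Graphs of actual curves, as opposed to isotopy classes, were introduced by Bowden--Hensel--Webb \cite{BHW} to construct quasimorphisms on groups of surface diffeomorphisms. Kimura--Kuno \cite{KK} and B\"oke \cite{Boke1,Boke2} extended their results to non-orientable surfaces, including $K$. A homogeneous quasimorphism on $\Homeo_0(K)$ pulls back to one which vanishes on the center of the universal covering group, so these results give no bound on the Euler number. Our proof of hyperbolicity adapts the bicorn arguments of Przytycki--Sisto \cite{PS} and Rasmussen \cite{Rasmussen}. The main step combines the idea of shortening, as in Rips--Sela \cite{RS}, with the limiting argument of Kobayashi and Luo which is used in \cite{MM} to show that the curve graph is unbounded. The passage from short loops to large triangles uses the maximizing paths of Neumann--Reeves \cite{NR}.

Theorem~\ref{rot} also has a consequence in higher genus. Let $Z$ be a closed M\"obius band in a surface $N$, identified with $\{\abs y\le1\}/\langle\tau\rangle$. Let $T_Z\in\Homeo_0(N)$ be given by $(x,y)\mapsto(x+1-\abs y,y)$ on $Z$ and by the identity elsewhere. This is the time-one map of a flow all of whose orbits are points or circles.

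\begin{thm}\label{twist}
Let $N$ be a closed non-orientable surface other than the projective plane. For every M\"obius band $Z\subset N$, the homeomorphism $T_Z$ has positive stable commutator length in $\Homeo_0(N)$.
\end{thm}

Our constant $C$ comes from a compactness argument and is not explicit. Theorem~\ref{main} shows that it is at least $1$.

\begin{quest*}
Does Theorem~\ref{main} hold with $C=1$, as it does for circle bundles?
\end{quest*}

\section{Some facts about one-sided curves}\label{sec:curves}

For a mod $2$ cycle $z$ in $M$, we write $[z]$ for its class in $H_1(M;\Z/2)=\Z/2$. A polygonal simple closed curve is a core if its class is nonzero, and it separates $M$ otherwise. A core generates $\pi_1(M)$. Since the mod $2$ intersection form is nonzero, we have:

\begin{fact*}
Any two one-sided simple closed curves in $M$ intersect.
\end{fact*}

Let $\CX$ be the graph whose vertices are the cores, two of them being adjacent if they have exactly one point in common. Let $d$ be its path metric. We make no transversality assumptions: the union of finitely many cores is always a finite graph, and the components of the intersection of two distinct cores are points and arcs.

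\begin{lem}\label{close}
If $\delta\cap\delta'$ has $k$ components, then $d(\delta,\delta')\le2k$. If $\delta\cap\delta'$ is an arc, or if $\delta=\delta'$, then some core meets $\delta\cup\delta'$ in a single point, and this point lies in $\delta\cap\delta'$.
\end{lem}

\begin{proof}
A core can be pushed off itself except at one point, which settles the case $\delta=\delta'$. Suppose that $\delta\cap\delta'$ is an arc $a$, and write $\delta=a\cup b$ and $\delta'=a\cup b'$. Push the two endpoints of $a$ slightly off $\delta$, in each case to the side away from $b'$. Join the new points by an arc running along $a$ and an arc running along $b$, each crossing $\delta$ at most once. Since $\delta$ is one-sided, the resulting core crosses $\delta$ exactly once. It misses $b'$ and must meet $\delta'$, so the crossing lies on $a$. This proves the second statement, and the first one for $k=1$.

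If $k>1$, let $b$ be the closure of a component of $\delta'\setminus\delta$. Its endpoints lie in different components of $\delta\cap\delta'$ and cut $\delta$ into arcs $a_1,a_2$. As $[a_1\cup b]+[a_2\cup b]=[\delta]$, one of these two curves is a core. It meets $\delta$ in an arc and $\delta'$ in at most $k-1$ components, and we conclude by induction.
\end{proof}

In particular $\CX$ is connected. The rest of this section is devoted to the following result.

\begin{prop}\label{hyperbolic}
The graph $\CX$ is Gromov hyperbolic.
\end{prop}

We use \cite[Proposition 3.1]{Bowditch}, which does not require local finiteness.

\begin{crit*}
Suppose that each pair of vertices $v,w$ of a connected graph lies in a chosen connected subgraph $\CL(v,w)$. Suppose that for some constant $h$, the subgraph $\CL(v,w)$ has diameter at most $h$ whenever $d(v,w)\le1$, and lies in the $h$--neighborhood of $\CL(v,z)\cup\CL(z,w)$ for all $v,w,z$. Then the graph is hyperbolic.
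\end{crit*}

Let $\CB(\delta,\delta')$ consist of $\delta$, of $\delta'$, and of all cores of the form $a\cup b$, where $a\subset\delta$ and $b\subset\delta'$ are arcs meeting exactly in their endpoints. This is a finite set, and its elements are called \emph{bicorns}.

\begin{lem}\label{path}
Every element of $\CB(\delta,\delta')$ is joined to $\delta'$ by a sequence in $\CB(\delta,\delta')$ whose consecutive terms are at distance at most $2$.
\end{lem}

\begin{proof}
Given a bicorn $\beta\ne\delta'$, it suffices to find a bicorn $\beta'$ with $d(\beta,\beta')\le2$ and $\beta'\setminus\delta'\subsetneq\beta\setminus\delta'$. If $\beta\cap\delta'$ is connected, take $\beta'=\delta'$.

Otherwise choose a component $b$ of $\beta\cap\delta'$ with $\beta\setminus b\subset\delta$. Starting at an endpoint $p$ of $b$, follow $\delta'$ away from $b$ until it next meets $\beta$, at a point $q\notin b$. Call this arc $b_0$. The points $p,q$ cut $\beta$ into arcs $b\cup a_1$ and $a_2$, with $a_1,a_2\subset\delta$. The classes of the curves $a_1\cup(b\cup b_0)$ and $a_2\cup b_0$ add up to $[\beta]$, so one of them is a bicorn $\beta'$. It meets $\beta$ in an arc, so $d(\beta,\beta')\le2$. Each $a_i$ joins two different components of $\beta\cap\delta'$, and hence the one we have discarded is not contained in $\delta'$.
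\end{proof}

\begin{lem}\label{slim}
For any cores $\delta,\delta',\varepsilon$, every $\beta\in\CB(\delta,\delta')$ is within distance $8$ of $\CB(\delta,\varepsilon)\cup\CB(\delta',\varepsilon)$.
\end{lem}

\begin{proof}
We may assume that $\beta=a\cup b$ as in the definition. Since $\varepsilon$ meets $\beta$, we may assume by symmetry that it meets $a$. Each component of $\varepsilon\setminus a$ can be closed up along $a$ to a simple closed curve, and the classes of these curves add up to $[\varepsilon]$. Thus there is a component $J$ which gives a core
\[\gamma=J\cup a'\in\CB(\delta,\varepsilon),\]
where $a'\subset a$ is an arc or a point.

Call a component of $J\setminus b$ \emph{inner} if both its endpoints lie on $b$. At most two components are not inner. If some inner component closes up along $b$ to a core, then this core belongs to $\CB(\delta',\varepsilon)$ and has connected intersection with $\beta$, and we are done by Lemma~\ref{close}.

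Otherwise the union of $b$ and the inner components is a connected graph in which every cycle has class zero. Let $U$ be a thin regular neighborhood of this graph, and let $a_0$ be the arc $a\setminus\operatorname{int}U$. Every component of $\partial U$ separates $M$, so the two endpoints of $a_0$ lie on the same component. Join them by an arc of that component to obtain a curve $\beta^*$. It differs from $\beta$ by a cycle in $U$, so it is a core, and $\beta^*\cap\beta=a_0$. The intersection $\beta^*\cap\gamma$ consists of $a_0\cap a'$, together with at most one point from each component of $J\setminus b$ which is not inner. Lemma~\ref{close} gives
\[d(\beta,\gamma)\le d(\beta,\beta^*)+d(\beta^*,\gamma)\le2+6.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{hyperbolic}]
Let $\CL(\delta,\delta')$ be the full subgraph on the vertices within distance $1$ of $\CB(\delta,\delta')$. It is connected by Lemma~\ref{path}. If $d(\delta,\delta')\le1$, then $\CB(\delta,\delta')=\{\delta,\delta'\}$ and $\CL(\delta,\delta')$ has diameter at most $3$. By Lemma~\ref{slim}, the criterion applies with $h=9$.
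\end{proof}

\section{Closed chains of cores}\label{sec:chains}

Identify $\pi_1(M)=\langle\tau\rangle$ with $\Z$, and orient each one-sided simple closed curve so that it represents $1$. Consider a cyclic sequence $\delta_0,\dots,\delta_{n-1},\delta_n=\delta_0$ of such curves in which $\delta_i\cap\delta_{i+1}$ is a single point $v_i$ for each $i$. Let $q_i$ be the embedded path which runs along $\delta_i$ in the positive direction from $v_{i-1}$ to $v_i$; it is constant if these points agree. The \emph{winding number} $w\in\Z$ of the sequence is the class of the loop $q_1q_2\cdots q_n$ in $\pi_1(M)$. In this section we prove the main step:

\begin{prop}\label{bounded}
For each $n$, the winding numbers of the closed paths of length $n$ in $\CX$ are bounded.
\end{prop}

We will make the curves geodesic in a punctured M\"obius band, so we begin by recalling what we need about geodesic laminations; see \cite{CEG,CB}.

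Let $S$ be a complete hyperbolic surface of finite area, orientable or not. Fix small disjoint open horoball neighborhoods of the cusps, so that a simple complete geodesic which enters one of them runs straight out to the cusp. Let $S_0$ be their complement. Every sequence of geodesic laminations has a subsequence which converges, in the Hausdorff sense on compact sets, to a geodesic lamination. Tangent directions converge as well. In particular, if two sequences are termwise disjoint then their limits do not cross transversely.

To a compact minimal lamination $\mu$ we associate an open subsurface $Y\supset\mu$. If $\mu$ is a closed geodesic, $Y$ is a thin metric collar of $\mu$, which is an annulus or a M\"obius band. Otherwise $Y$ is the interior of the subsurface with geodesic boundary filled by $\mu$. In the second case each component of $Y\setminus\mu$ is an ideal polygon, a once-punctured ideal polygon, or a crown, that is, an annulus between a boundary geodesic of $Y$ and a cycle of leaves.

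\begin{lem}\label{long}
Let $\lambda^k$ be finite unions of disjoint simple geodesics running from cusp to cusp. Suppose that every $\lambda^k$ meets $Y$, and that the $\lambda^k$ converge to a lamination $\Lambda$ which does not cross $\mu$ transversely. Then $\mu\subset\Lambda$, and the minimal length of a component of $\lambda^k\cap Y\cap S_0$ tends to infinity.
\end{lem}

\begin{proof}
We first check two properties of $Y$.
\begin{enumerate}
\item There is a compact set $Y_0\subset Y\cap S_0$ which meets every component of every $\lambda^k\cap Y$.
\item If a simple complete geodesic passes through $p\in Y$ and does not cross $\mu$ transversely, then one of its two rays from $p$ stays in $Y$ and accumulates on all of $\mu$.
\end{enumerate}

Suppose that $\mu$ is closed. In the universal cover, consider a geodesic at small positive distance from a lift of $\mu$. Its projection to that lift is a finite interval longer than twice the length of $\mu$, so the geodesic crosses one of its own translates. Hence a lift of a simple geodesic which enters the collar of a lift of $\mu$ must cross that lift, equal it, or be asymptotic to it. This gives (1), with $Y_0=\mu$, and (2).

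Suppose that $\mu$ is not closed. For (1), remove from $Y\cap S_0$ thin collars of the boundary geodesics; no geodesic arc with both ends on the boundary lies in such a collar. Property (2) holds for leaves of $\mu$, since every half-leaf is dense. A geodesic ray starting in $Y\setminus\mu$ and missing $\mu$ either runs into a spike of its component, or runs to the puncture of that component, or reaches or spirals to its boundary geodesic. Two opposite rays cannot both run to the puncture, and by convexity of the distance function they cannot both approach the boundary geodesic. So one of them runs into a spike and is asymptotic to a half-leaf of $\mu$. This gives (2).

Now choose any component of $\lambda^k\cap Y$ for each $k$, and a point of $Y_0$ on it. After passing to a subsequence these points converge to some $p\in\Lambda\cap Y_0$. Apply (2) to the leaf of $\Lambda$ through $p$. As $\Lambda$ is closed, it contains $\mu$. The ray given by (2) does not run to a cusp, so it stays in $Y\cap S_0$. The chosen components follow it for longer and longer times, which proves the second claim.
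\end{proof}

We also need the following form of the change of coordinates principle.

\begin{lem}\label{short}
For a compact Riemannian surface $W$ there is a constant $L$ with the following property. For any finite system of disjoint properly embedded arcs in $W$, some homeomorphism fixing $\partial W$ pointwise takes each of the arcs to one which is homotopic, relative to its endpoints, to a path of length at most $L$.
\end{lem}

\begin{proof}
Inessential arcs are homotopic to embedded arcs in $\partial W$ and can be ignored. Up to homeomorphisms of $W$, and isotopies which may move the boundary, there are finitely many systems of disjoint, pairwise non-parallel essential arcs. The classes represented by homeomorphisms fixing $\partial W$ pointwise have finite index in the mapping class group. So after applying such a homeomorphism, and an isotopy relative to $\partial W$, each of our arcs has bounded length outside a collar of $\partial W$ and meets the collar only in its two end segments. The end segments in one component of the collar are disjoint, so they wind around it the same number of times up to bounded error. We remove this winding by a power of the Dehn twist in that component.
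\end{proof}

\begin{proof}[Proof of Proposition~\ref{bounded}]
Assume that there are closed paths of length $n$ with $\abs w$ arbitrarily large. For each of them choose a set $P\subset M$ of at most $3n$ points, containing all the $v_i$ and at least two points of each $\delta_i$. Up to homeomorphisms of $M$ acting trivially on $\pi_1(M)$, the pair $(\delta_0,P)$ is determined by the numbers of points of $P$ on and off $\delta_0$. We may therefore assume that $\delta_0$ and $P$ are the same for all our paths. Fix a complete hyperbolic metric of finite area on $S=M\setminus P$.

\medskip
\noindent\textbf{Step 1: straightening.}
Call a one-sided simple closed curve in $M$ \emph{straight} if it contains at least two points of $P$ and its intersection with $S$ is a union of geodesics. Its \emph{length} is the length of its intersection with $S_0$. There are only finitely many straight curves of length less than a given number. A \emph{necklace} is a cyclic sequence of $n$ straight curves in which consecutive curves meet in exactly one point, and this point belongs to $P$.

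Suppose that a cyclic sequence satisfies all these conditions, except that the arcs into which $P$ cuts the curves need not be geodesic. Each arc has distinct endpoints, so it is essential in $S$. The arcs of $\delta_i\cup\delta_{i+1}$ are disjoint in $S$. No two of them are homotopic, since two with the same pair of endpoints make up the whole of $\delta_i$ or of $\delta_{i+1}$, and these curves are essential in $M$. Their geodesic representatives are therefore simple and pairwise disjoint. Replacing every arc by its geodesic representative thus yields a necklace. It has the same winding number, because each arc has only been changed by a homotopy in $M$ relative to its endpoints.

\medskip
\noindent\textbf{Step 2: a minimal sequence.}
Call $(\delta_0,\dots,\delta_{j-1})$ \emph{bad} if it is the initial segment of necklaces with $\abs w$ arbitrarily large. By Step 1 there is a bad segment with $j=1$, and there is clearly none with $j=n$. Fix a bad segment with $j$ maximal. For each $k$, among all necklaces which begin with this segment and have $\abs w\ge k$, choose one
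\[(\delta_0^k,\dots,\delta_{n-1}^k)\]
for which the length of $\delta_j^k$ is minimal. By maximality of $j$, no curve occurs as $\delta_j^k$ for infinitely many $k$. So the length of $\delta_j^k$ tends to infinity.

Pass to a subsequence so that $\delta_i^k\cap S$ converges to a lamination $\Lambda_i$ for each $i$. Consecutive limits do not cross transversely. Since $\delta_j^k$ consists of at most $\abs P$ geodesics, it contains longer and longer geodesic segments in $S_0$. Taking a limit of their midpoints, we find a leaf of $\Lambda_j$ contained in $S_0$. Its closure contains a compact minimal lamination $\mu$. Let $Y$ be the associated subsurface. After passing to a further subsequence, for each $i$ the curve $\delta_i^k$ meets $Y$ either for all $k$ or for none. For $i=j$ it does meet $Y$.

By Lemma~\ref{long}, if $\mu\subset\Lambda_i$ and $\delta_{i\pm1}^k$ meets $Y$, then $\mu\subset\Lambda_{i\pm1}$. On the other hand, the curves with indices $0,\dots,j-1$ do not depend on $k$, so their limits do not contain $\mu$. It follows that there is $m$, with $j\le m\le n-1$, such that
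\[\delta_j^k,\dots,\delta_m^k\ \text{ meet }Y,\qquad\delta_{j-1}^k\text{ and }\delta_{m+1}^k\ \text{ do not.}\]

\medskip
\noindent\textbf{Step 3: shortening.}
Let $W$ be the compact surface obtained by completing $Y\cap S_0$ in its path metric. Apply Lemma~\ref{short} to the arcs of $\delta_j^k$ in $W$. Extending the resulting homeomorphism by the identity, we get a homeomorphism $\phi$ of $M$ which fixes $P$, $\delta_{j-1}^k$ and $\delta_{m+1}^k$ pointwise. In the cyclic sequence
\begin{equation}\label{bent}
\delta_0^k,\dots,\delta_{j-1}^k,\ \phi(\delta_j^k),\dots,\phi(\delta_m^k),\ \delta_{m+1}^k,\dots,\delta_n^k=\delta_0^k
\end{equation}
consecutive curves meet in the same single points as before.

We claim that \eqref{bent} has the same winding number as the original necklace. The curves $\delta_{j-1}^k$ and $\delta_{m+1}^k$ are one-sided, so they intersect, and the preimage of their union in $\R^2$ is connected. Hence $\phi$ has a lift $\tilde\phi$ which fixes this whole preimage pointwise. This lift commutes with $\tau$, so $\phi$ respects the orientations of our curves. A lift of the path $q_j\cdots q_m$ has both endpoints in the fixed set of $\tilde\phi$. Thus $q_j\cdots q_m$ and its image under $\phi$ are homotopic in $M$ relative to their endpoints, and the claim follows.

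By Lemma~\ref{long}, for large $k$ every arc of $\delta_j^k$ in $W$ is longer than the constant $L$ of Lemma~\ref{short}. So $\phi(\delta_j^k)$ can be made strictly shorter than $\delta_j^k$ by a homotopy supported in $W$. A geodesic between two cusps is the shortest path in its homotopy class between the corresponding horoball neighborhoods. Straightening \eqref{bent} therefore gives a necklace with the same initial segment, the same winding number, and a shorter curve in position $j$. This contradicts the choice made in Step 2.
\end{proof}

\begin{rem}
The claim in Step 3 is where the M\"obius band differs from the annulus. Two essential curves in an annulus can be disjoint. A Dehn twist supported between them fixes both, but none of its lifts fixes both of their preimages pointwise.
\end{rem}

\section{The rotation number}\label{sec:rot}

In this section we prove Theorem~\ref{rot}. Recall that a real function $\varphi$ on a group is a \emph{quasimorphism} if its \emph{defect}, the supremum of $\abs{\varphi(fh)-\varphi(f)-\varphi(h)}$, is finite. Its homogenization $f\mapsto\lim\varphi(f^k)/k$ is a quasimorphism at bounded distance from $\varphi$. A homogeneous quasimorphism of defect $D$ is additive on commuting elements, and its absolute value on a product of $g$ commutators is at most $(2g-1)D$; see \cite[Chapter 2]{scl}.

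A \emph{marked core} is a pair $\xi=(\delta,u)$, where $\delta$ is a core and $u\colon\tilde\delta\to\R$ is a homeomorphism with $u\circ\tau=u+1$. Let $\CY$ be the graph of marked cores, two being adjacent if the underlying cores are. Forgetting the marking changes distances by at most $2$, so $\CY$ is hyperbolic by Proposition~\ref{hyperbolic}. The group $\GPL$ of piecewise linear elements of $\CG$ acts on $\CY$ by $f(\delta,u)=(f\delta,u\circ f^{-1})$.

For adjacent vertices $\xi=(\delta,u)$ and $\xi'=(\delta',u')$, set
\[c(\xi,\xi')=u(p)-u'(p),\qquad p\in\tilde\delta\cap\tilde\delta'.\]
This does not depend on $p$, is antisymmetric, and is invariant under $\GPL$. For an edge path $\omega$, let $c(\omega)$ be the sum of $c$ over its edges and let $\abs\omega$ be its length.

\begin{lem}\label{linear}
There is $A>0$ such that $\abs{c(\omega)}\le A\abs\omega$ for every closed path $\omega$ in $\CY$.
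\end{lem}

\begin{proof}
Let $\omega$ have vertices $(\delta_i,u_i)$, length $n$ and winding number $w$. Lift the loop $q_1\cdots q_n$ to a path through lifts $p_0,\dots,p_n=\tau^wp_0$ of the points $v_i$. Then
\[c(\omega)=\sum_{i=1}^n\big(u_i(p_i)-u_i(p_{i-1})\big)-w,\]
and each term of the sum lies in $[0,1)$. By Proposition~\ref{bounded}, $c$ is bounded on closed paths of any given length.

Since $\CY$ is hyperbolic, there is $n_0$ such that every nonconstant closed path has a subpath of length at most $n_0$ which is not geodesic \cite[Chapter III.H.1]{BH}. Let $A$ bound $\abs c$ on closed paths of length at most $2n_0$. Replacing the subpath by a geodesic shortens $\omega$ and changes $c(\omega)$ by at most $A$. The lemma follows by induction.
\end{proof}

The next lemma uses the construction of Neumann--Reeves \cite{NR}.

\begin{lem}\label{cocycle}
There are an antisymmetric $\GPL$--invariant function $s$ on pairs of marked cores and a constant $B$ such that
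\begin{equation}\label{additive}
\abs{s(\xi,\eta)+s(\eta,\zeta)-s(\xi,\zeta)}\le B
\end{equation}
for all $\xi,\eta,\zeta$. Moreover, if $\xi=(\delta,u)$ and $\xi'=(\delta',u')$ are such that $\delta\cap\delta'$ is connected, then
\begin{equation}\label{local}
\abs{s(\xi,\xi')-\big(u(p)-u'(p)\big)}\le B\qquad\text{for all }p\in\tilde\delta\cap\tilde\delta'.
\end{equation}
\end{lem}

\begin{proof}
Call $c(\omega)-(A+1)\abs\omega$ the \emph{value} of a path $\omega$, and let $r(\xi,\eta)$ be the supremum of the values of the paths from $\xi$ to $\eta$. If $\omega$ and $\omega_0$ have the same endpoints, Lemma~\ref{linear} gives
\begin{equation}\label{compare}
c(\omega)-(A+1)\abs\omega\le c(\omega_0)+A\abs{\omega_0}-\abs\omega.
\end{equation}
So $r$ is finite. Set $s(\xi,\eta)=\frac12\big(r(\xi,\eta)-r(\eta,\xi)\big)$. By \eqref{compare}, every path $\omega_0$ from $\xi$ to $\eta$ satisfies
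\[\abs{s(\xi,\eta)-c(\omega_0)}\le(A+1)\abs{\omega_0}.\]
In the situation of \eqref{local}, Lemma~\ref{close} provides a path $\omega_0$ of length at most $2$ with $c(\omega_0)=u(p)-u'(p)$ for some $p\in\tilde\delta\cap\tilde\delta'$. The function $u-u'$ varies by at most $2$ on this set. This proves \eqref{local} for any $B\ge2A+4$.

Call a path from $\xi$ to $\eta$ \emph{good} if its value is at least $r(\xi,\eta)-1$. Let $\omega$ be a subpath of a good path and let $\omega_0$ be a geodesic with the same endpoints. The value of $\omega_0$ exceeds that of $\omega$ by at most $1$. Together with \eqref{compare}, this yields
\[\abs\omega\le(2A+1)\abs{\omega_0}+1.\]
Good paths are therefore uniform quasigeodesics.

Given three vertices, choose a good path for each of the six ordered pairs. By stability of quasigeodesics and thinness of triangles, there is a vertex $\theta$ within a uniform distance $R$ of all six paths. A detour to $\theta$ and back along the same route does not change $c$, and so lowers the value by at most $2R(A+1)$. Hence
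\[r(\xi,\eta)-1-2R(A+1)\le r(\xi,\theta)+r(\theta,\eta)\le r(\xi,\eta),\]
where the second inequality comes from concatenating paths. The same holds for the other five pairs. Thus $s(\xi,\eta)$ is uniformly close to $s(\xi,\theta)-s(\eta,\theta)$, and likewise for $s(\eta,\zeta)$ and $s(\xi,\zeta)$. This proves \eqref{additive}.
\end{proof}

Fix a marked core $\xi_0=(\delta_0,u_0)$. By \eqref{additive},
\[\varphi(f)=s(\xi_0,f\xi_0)\]
is a quasimorphism on $\GPL$, and another choice of $\xi_0$ changes it by a bounded amount. Suppose that $f\in\GPL$ preserves a line $\tilde\delta$. Using a marking $u$ of $\delta$ as base point, we see from \eqref{local} that $\varphi(f^k)$ stays at bounded distance from $u(p)-u(f^{-k}p)$, for $p\in\tilde\delta$. So the homogenization of $\varphi$ takes $f$ to its translation number on $\tilde\delta$. In particular it takes $\tau$ to $1$.

It remains to pass to arbitrary homeomorphisms. We give $\CG$ the compact-open topology, which makes it a topological group.

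\begin{lem}\label{continuity}
The function $\varphi$ is bounded on a neighborhood of the identity in $\GPL$.
\end{lem}

\begin{proof}
Choose cores $\gamma,\gamma'$ so that $\delta_0,\gamma,\gamma'$ are pairwise adjacent with three distinct intersection points, like three generic lines in the projective plane. Let $z=\gamma\cap\gamma'$. Let $U$ be a small closed disk around $z$ which misses $\delta_0$ and meets $\gamma'$ in an arc, and let $J\subset\gamma\cap\operatorname{int}U$ be a closed arc with $z$ in its interior. Fix lifts $\tilde z\in\tilde J\subset\tilde U$. If $f$ is close to the identity, then $f\tilde J\subset\tilde U$, the core $f\delta_0$ misses $U$, and $f\gamma\cap\gamma'\subset fJ$.

Let $z_1$ and $z_2$ be the first and last points of $fJ$ on $\gamma'$. In $f\gamma$, replace the part of $fJ$ between them by the part of $\gamma'\cap U$ between them. The result is a core $\beta$ which has connected intersection with $\gamma'$ and is adjacent to $f\delta_0$.

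Fix a marking $u'$ of $\gamma'$ and a point $p\in\tilde\delta_0\cap\tilde\gamma'$. Let $p'$ be the first point of $\tilde\delta_0$ after $\tilde z$ along $\tilde\gamma$. These choices do not depend on $f$. Let $\tilde z_2\in\tilde U$ be the lift of $z_2$, and let $u_\beta$ be any marking of $\beta$. Applying \eqref{additive} and \eqref{local} to the sequence $\delta_0,\gamma',\beta,f\delta_0$, we find that $\varphi(f)$ is within $5B$ of
\[\big(u_0(p)-u'(p)\big)+\big(u'(\tilde z_2)-u_\beta(\tilde z_2)\big)+\big(u_\beta(fp')-u_0(p')\big).\]
The points $\tilde z_2$ and $fp'$ are joined by a lift of an embedded arc of $\beta$, so the two values of $u_\beta$ differ by less than $1$. The other terms are bounded independently of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rot}]
Homeomorphisms of a surface can be approximated by piecewise linear ones \cite[Chapter 6]{Moise}. Applying this to $M$ and lifting, we see that $\GPL$ is dense in $\CG$. For each $f\in\CG$ choose a sequence $f_k\in\GPL$ converging to $f$, constant if $f\in\GPL$, and put $\psi(f)=\limsup\varphi(f_k)$.

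If $f'_l\in\GPL$ is any sequence converging to $f$, then $f_k^{-1}f'_l$ tends to the identity as $k,l\to\infty$. By Lemma~\ref{continuity} and the quasimorphism property, there is a constant $B'$, independent of $f$, such that $\abs{\varphi(f_k)-\varphi(f'_l)}\le B'$ for large $k,l$. Hence $\psi(f)$ is finite and $\abs{\psi(f)-\varphi(f_l')}\le B'$ for large $l$. Since $f_kh_k$ converges to $fh$, it follows that $\psi$ is a quasimorphism on $\CG$. It extends $\varphi$, so its homogenization $\rot$ has the required properties.
\end{proof}

\section{The proofs of Theorems~\ref{main} and \ref{twist}}

Write $K=\R^2/\langle\tau,\sigma\rangle$, where $\sigma(x,y)=(x,y+2)$. The circle $\R/2\Z$ acts on $K$ by horizontal translations. Under this action a point traces out a loop representing $\tau^2$, which generates the center of $\pi_1(K)$. If $Q\to\Sigma$ is the principal circle bundle with Euler number $e$, then $E_e=(Q\times K)/S^1$.

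\begin{proof}[Proof of Theorem~\ref{main}]
The quotient map $Q\times K\to E_e$ gives a homomorphism $\pi_1(Q)\to\pi_1(E_e)$. Its image commutes with the fiber group $\pi_1(K)$, and it takes the class of the circle fiber to $\tau^{\pm2}$. By the standard presentation of $\pi_1(Q)$, there are therefore elements $a_i,b_i\in\pi_1(E_e)$ which commute with $\tau$ and satisfy
\begin{equation}\label{relation}
[a_1,b_1]\cdots[a_g,b_g]=\tau^{\pm2e}.
\end{equation}

Suppose that $E_e$ is topologically flat. Its universal cover is then $\widetilde\Sigma\times\R^2$, and the deck transformations preserve the product structure. So $\pi_1(E_e)$ acts on $\R^2$ by homeomorphisms, extending the deck action of $\pi_1(K)$. The elements $a_i,b_i$ act as elements of $\CG$. Let $D$ be the defect of $\rot$. Applying $\rot$ to \eqref{relation} gives
\[2\abs e\le(2g-1)D.\]
The pullback of $E_e$ to a connected cover of $\Sigma$ of degree $k$ is also flat. It has Euler number $ke$, and its base has genus $k(g-1)+1$. Hence $2k\abs e\le(2k(g-1)+1)D$ for all $k$. Letting $k\to\infty$ proves the inequality with $C=D/2$.

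For the converse we extend the circle action on $K$ to an action of $\SO_0(2,1)\cong\PSL_2\R$. Consider the real-analytic surface
\[K'=\big\{([v],t)\in\R P^2\times\R\ \big\vert\ t^2\abs v^2=v_1^2+v_2^2-v_3^2\big\},\]
where $\abs v$ is the Euclidean norm. An element $h\in\SO_0(2,1)$ acts on it by
\[h([v],t)=\big([hv],\,t\abs v/\abs{hv}\big).\]
For $\abs v=1$ the equation reads $t^2+2v_3^2=1$. Let $\pi x$ be the argument of $(v_1,v_2)$, and write $(t,\sqrt2\,v_3)=(\cos\pi y,\sin\pi y)$. Replacing $v$ by $-v$ corresponds to $\tau$. These coordinates identify $K'$ with $K$, and the action of $\SO(2)$ with our circle action. If $\abs e\le2g-2$, then the principal $\PSL_2\R$--bundle associated to $Q$ is flat \cite{Wood,Goldman}. Hence so is $E_e$, and its holonomy is real-analytic.
\end{proof}

\begin{rem}
The proof of the inequality uses only that the $a_i$ and $b_i$ commute with $\tau$. It therefore applies equally to the bundle with fiber the open M\"obius band associated to $Q$.
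\end{rem}

\begin{proof}[Proof of Theorem~\ref{twist}]
It suffices to find a homogeneous quasimorphism on $\Homeo_0(N)$ which does not vanish on $T_Z$.

Suppose first that $\chi(N)<0$. Triangulate $N$ so that $T_Z$ is piecewise linear and the central curve of $Z$ is polygonal. The cover of $N$ corresponding to $\pi_1(Z)$ is an open M\"obius band, which we identify piecewise linearly with $M$. Since $\pi_1(N)$ has trivial center, each element of $\Homeo_0(N)$ has a unique lift to the universal cover which commutes with all deck transformations; it is obtained by lifting an isotopy. This gives a homomorphism $\Homeo_0(N)\to\CG$. The lift of $T_Z$ preserves the preimage of a core and moves it by one period, so $\rot$ takes the value $\pm1$ on it.

Now let $N=K$. The complement of $Z$ is again a M\"obius band, so we may assume that $Z$ is the image of $\{\abs y\le\frac12\}$, with its standard coordinates rescaled vertically. The lifts of elements of $\Homeo_0(K)$ which commute with all deck transformations form a central extension $H\subset\CG$ of $\Homeo_0(K)$ by $\langle\tau^2\rangle$. Let $V(x,y)=(x,y+1)$. Since $V\tau V^{-1}=\sigma\tau$ is a deck transformation, we also have $V^{-1}HV\subset\CG$. The homogeneous quasimorphism
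\[f\mapsto\rot(f)-\rot(V^{-1}fV)\]
on $H$ vanishes on $\tau^2$, so it descends to $\Homeo_0(K)$. The natural lift of $T_Z$ translates the line $y=0$ by $1$ and fixes the line $y=1$ pointwise. The value on $T_Z$ is therefore $1$.
\end{proof}

\end{document}
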